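# Leray–Hopf solutions for power-law fluids below the exponent $2d/(d+2)$, and for ideal fluids in bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $1<p<2d/(d+2)$. We prove that the equations of an incompressible power-law fluid have a global Leray–Hopf solution for every finite-energy initial velocity, on the torus and on every bounded open set. The solution can be chosen to satisfy the energy equality at all times except at most one, or to have non-increasing total energy. The same statements hold for the Euler equations, also in the presence of boundaries. The proof treats the Reynolds stress as the plastic stress of a Bingham fluid whose yield threshold is the spare energy.

## 1. Introduction

### 1.1 The result

Let $d\ge2$, and let $\Omega$ be $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ or a nonempty bounded open subset of $\mathbb R^d$. We consider
$$\partial_tv+\operatorname{div}(v\otimes v)+\nabla\pi=\operatorname{div}S(Dv),\qquad \operatorname{div}v=0,\qquad v(0)=v_0 .$$
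Here $Dv$ is the symmetric gradient, and $S$ maps the space $\mathbb S$ of symmetric matrices to itself. There are two cases.

**(P) Power-law fluids with no-slip boundary.** We assume $1<p<\frac{2d}{d+2}$ and $S(0)=0$. For some $\delta\ge0$ and $c,C>0$, and all $P\ne Q$, we assume
$$
\begin{aligned}
(S(P)-S(Q)):(P-Q)&\ge c(\delta+|P|+|Q|)^{p-2}|P-Q|^2,\\
|S(P)-S(Q)|&\le C(\delta+|P|+|Q|)^{p-2}|P-Q|.
\end{aligned}\tag{1.1}
$$
This is the usual $(p,\delta)$-structure. It covers $S(P)=(\delta+|P|)^{p-2}P$ and $S(P)=(\delta^2+|P|^2)^{(p-2)/2}P$. For $d=3$ the range is $1<p<6/5$.

**(E) Ideal fluids with impermeable boundary.** Here $S=0$.

Let $\mathcal V$ be the space of smooth, compactly supported, divergence-free fields on $\Omega$. Let $H$ be its closure in $L^2$, with product $(\cdot,\cdot)$ and norm $\|\cdot\|$. In case (P), put $[v]=\|Dv\|_{L^p}$ and let $V$ be the closure of $\mathcal V$ in the norm $\|v\|+[v]$. In case (E), put $V=H$ and $[v]=0$, and fix any $p\in(1,2)$.

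Let $W$ be the closure of $\mathcal V$ in $H^1$. In case (E) on a bounded Lipschitz domain, take instead the larger space $W=H\cap H^1$, whose elements need only be tangent to the boundary. Our test fields are
$$Y=\{\varphi\in W:\ D\varphi\in L^\infty\},\qquad \mathcal V\subset Y\subset V .$$

A *weak solution* is a field $v\in\mathcal X:=C_w([0,\infty);H)\cap L^p_{loc}([0,\infty);V)$ such that
$$(v(t),\varphi)=(v_0,\varphi)+\int_0^t\!\!\int_\Omega\big(v\otimes v-S(Dv)\big):D\varphi\qquad(t\ge0,\ \varphi\in Y).\tag{1.2}$$
This implies the usual distributional formulation. Put
$$\mathcal D_v(t)=\int_0^t\!\!\int_\Omega S(Dv):Dv,\qquad \mathcal E_v(t)=\tfrac12\|v(t)\|^2+\mathcal D_v(t),\qquad E_0=\tfrac12\|v_0\|^2 .$$
A weak solution with $\mathcal E_v\le E_0$ is called *Leray–Hopf*, or *admissible* in case (E).

**Theorem.** *Assume (P) or (E), and let $v_0\in H$.*

*(a) There are a weak solution $v$ and $t_*\in[0,\infty]$ such that $\mathcal E_v(t)\le E_0$ for all $t$, and $\mathcal E_v(t)=E_0$ for all $t\neq t_*$.*

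*(b) There is a weak solution $v$ such that $\mathcal E_v$ is right-continuous and $\mathcal E_v(t)\le\mathcal E_v(s)$ for all $0\le s\le t$.*

In particular, the solution in (a) is strongly continuous in $L^2$ except at one positive time at most.

### 1.2 Previous results and what is new

**Power-law fluids.** The existence theory begun by Ladyzhenskaya and Lions culminated in the theorem of Diening, Růžička and Wolf [9], which covers $p>2d/(d+2)$. See [5, §1.2] for the energy inequality in that range. Below this exponent $W^{1,p}$ does not embed in $L^2$, and the best results known to me are the following.

- Abbatiello and Feireisl [1] construct dissipative solutions for all data. Their momentum equation contains an additional measure-valued Reynolds stress.
- Burczak, Modena and Székelyhidi [5] construct Leray–Hopf solutions on $\mathbb T^d$, but only for initial data produced by their scheme. For arbitrary data they construct distributional solutions with no energy inequality.

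The Theorem gives Leray–Hopf solutions for all data in the whole range $1<p<2d/(d+2)$.

**Euler equations.** Wiedemann [13] obtained weak solutions for all data, without admissibility. Székelyhidi and Wiedemann [12] obtained admissible solutions for a dense set of data. Demmel and Wiedemann [8] recently obtained admissible solutions for all data on $\mathbb T^d$, with energy equality at almost every time. In [8, §1.4] they state that domains with boundary remain open, and that their solutions might violate the strong energy inequality in (b). The Theorem settles both points. On the torus it also reduces their null set of exceptional times to at most one time.

**Not covered.** The single exponent $p=2d/(d+2)$ remains open. Nothing is claimed about uniqueness or the local energy inequality.

### 1.3 Method and credits

Abbatiello, Los, Málek and Souček [2, Propositions 3.1 and 5.3], extending an observation of Chupin and Mathé [6], describe the plastic stress $Z$ of a Bingham fluid with variable yield threshold $\tau$ by two scalar constraints:
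$$|Z|\le\tau,\qquad Z:Dv\ge\tau|Dv|.$$
They pass to the limit in these inequalities instead of the tensorial law.

We apply this idea to the Reynolds force $Z$. For a suitable gauge $\Psi(\varphi)\simeq\|D\varphi\|_{L^\infty}$, our constraints are
$$\text{(C1)}\quad\langle Z,\varphi\rangle\le\tau\Psi(\varphi)\ \text{ for all }\varphi\in Y,\qquad\qquad\text{(C2)}\quad\langle Z,v\rangle\ge\tau\Psi(v).$$
By duality, (C1) says that $Z$ can be generated by interior oscillations of kinetic energy $\tau$. This removes the need for spatial mollification, and so allows boundaries. Constraint (C2) supplies the compactness that the viscosity lacks, and lets us recover the nonlinear viscous law exactly.

Several other ideas are borrowed. Creating spare energy by restarting and averaging appears, for Euler, in [8]. The convex inequality (2.7) below is of the energy-variational type of [10]. Convex integration for fluids is due to De Lellis and Székelyhidi; see [7]. Lemma 7 is a variant of the intermittent jets and temporal correctors of [3, 4, 5].

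## 2. Preliminaries

Unless stated otherwise, $c$ and $C$ depend only on $\Omega$, $S$ and $E_0$. For a symmetric tensor field $E$, write $\langle\operatorname{div}E,\varphi\rangle=-\int E:D\varphi$. Put
$$Av=-\operatorname{div}S(Dv),\qquad \mathcal D(u,v;t)=\int_0^t\langle Au-Av,u-v\rangle .$$
A *viscous force* is a $V^*$-valued function $f=-\operatorname{div}\Sigma$, where $\Sigma\in L^{p'}(J\times\Omega)$ for bounded time intervals $J$. In case (E) all viscous forces are zero by convention, and statements about them are trivial.

### 2.1 The viscous stress

Let $\varrho(P,Q)=(S(P)-S(Q)):(P-Q)$. In case (P) there is $K\ge1$ such that
$$\varrho(P,Q)\le K\big(\varrho(P,N)+\varrho(N,Q)\big),\tag{2.1}$$
$$|S(P)-S(Q)|\le C|P-Q|^{p-1},\qquad |P-Q|^p\le C\big(\varrho(P,Q)+1+|Q|^p\big),\tag{2.2}$$
$$|S(P):P-S(Q):Q|\le C\varrho(P,Q)+C\varrho(P,Q)^{1/2}\varrho(Q,0)^{1/2}.\tag{2.3}$$

Indeed, $\varrho(P,Q)\simeq\phi(|P-Q|)$, where $\phi(r)=(\delta+|P|+r)^{p-2}r^2$ is increasing and $\phi(2r)\le4\phi(r)$. By symmetry we may assume $|P-Q|\le2|P-N|$, and (2.1) follows.

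The first bound in (2.2) is immediate. For the second, distinguish whether $|P-Q|\ge\delta+|Q|$.

The left side of (2.3) is at most
$$C(\delta+|P|+|Q|)^{p-2}(|P|+|Q|)|P-Q|\le C\varrho(P,Q)^{1/2}\big(\varrho(P,0)+\varrho(Q,0)\big)^{1/2},$$
and (2.1) gives (2.3).

In case (E) set $K=1$. In both cases fix
$$\beta=\frac1{2K},\qquad\theta=1-\beta .$$

Consider $B(t)u=\gamma^{-1}\big(A(y(t)+\gamma u)-f(t)\big)$ for $t\ge t_0$. Here $\gamma\in\{\theta,1\}$, $y\in L^p_{loc}([t_0,\infty);V)$, and $f$ is a viscous force. This operator is monotone and continuous in $u$. By (2.2) and Young's inequality there is $M\in L^1_{loc}([t_0,\infty))$ with
$$|\langle Bu,\varphi\rangle|\le C([u]^p+M)^{1/p'}[\varphi],\qquad\langle Bu,u\rangle\ge c[u]^p-M.\tag{2.4}$$
We use two classical facts about such operators [11].

**(M1)** Suppose $u_n\rightharpoonup u$ in $L^p(t_0,T;V)$, $Bu_n\rightharpoonup F$ in the dual space, and $\limsup\int\langle Bu_n,u_n\rangle\le\int\langle F,u\rangle$. Then $F=Bu$.

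**(M2)** The problem $\partial_tz+Bz=0$, $z(t_0)=0$, has a solution $z\in C([t_0,\infty);H)\cap L^p_{loc}([t_0,\infty);V)$. It satisfies $\frac12\|z(t)\|^2+\int_{t_0}^t\langle Bz,z\rangle=0$.

### 2.2 Test fields

Let $Y_0=\{\varphi\in Y:D\varphi=0\}$, a finite-dimensional space of rigid motions. The embedding $W\subset H$ is compact. Korn's inequality gives
$$\|\varphi\|_{W^{1,q}}\le C_q\big(\|\varphi\|+\|D\varphi\|_{L^q}\big)\qquad(\varphi\in W,\ 2\le q<\infty),\tag{2.5}$$
and the term $\|\varphi\|$ can be dropped if $\varphi\perp Y_0$. For irregular $\Omega$, extend by zero to a ball. In particular, $D(W)$ is closed in $L^2$. For $u\in Y$ we also have $\int u\otimes u:Du=\frac12\int u\cdot\nabla|u|^2=0$.

Let $X$ be the space of functionals on $Y$ of the form $\operatorname{div}E$ with $E\in L^1(\Omega;\mathbb S)$. Give it the norm
$$\|Z\|_*=\sup\{\langle Z,\varphi\rangle:\ \varphi\in Y,\ \|D\varphi\|_{L^\infty}\le1\}.$$
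Then $\|\operatorname{div}E\|_*\le\|E\|_{L^1}$. By (2.5), the Riesz representation theorem and compactness,
$$\{w\in H:\ w\perp Y_0\}\ \text{ embeds compactly in }X.\tag{2.6}$$

Define
$$\Psi(\varphi)=2\operatorname*{ess\,sup}_{\Omega}\lambda_{\max}(-D\varphi)\qquad(\varphi\in Y).$$
This functional is sublinear. Since $\operatorname{tr}D\varphi=0$, it is comparable to $\|D\varphi\|_{L^\infty}$. Extended by $+\infty$ outside $Y$, it is weakly lower semicontinuous on $H$.

Choose $\varphi_j\in Y$ such that the pairs $(\varphi_j,\Psi(\varphi_j))$ are dense in the set $\{(\varphi,\Psi(\varphi)):\varphi\in Y\}\subset H^1\times\mathbb R$. Let $V_n=\operatorname{span}(\varphi_1,\dots,\varphi_n)$, and let $P_n$ be the orthogonal projection of $H$ onto $V_n$. Then $\bigcup V_n$ is dense in $H$.

Every $\varphi\in Y$ is an $H^1$-limit of elements $\varphi_j$ with $\Psi(\varphi_j)\to\Psi(\varphi)$, and hence with $D\varphi_j\overset*\rightharpoonup D\varphi$ in $L^\infty$. So (1.2), and (2.7) below, need only be checked for the $\varphi_j$.

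### 2.3 Relaxed flows

For $\varphi\in Y$, the quadratic form
$$\mathcal Q_\varphi(v)=\int_\Omega v\otimes v:D\varphi+\tfrac12\Psi(\varphi)\|v\|^2$$
is nonnegative. It is therefore convex and weakly lower semicontinuous on $H$.

A *relaxed flow* on a time interval is a triple $(v,f,e)$ with the following properties. The field $v$ is weakly continuous in $H$, $f$ is a viscous force, and $e\ge\frac12\|v\|^2$ is measurable and locally bounded. For all $s<t$ and $\varphi\in Y$,
$$(v(s)-v(t),\varphi)+\int_s^t\big(\mathcal Q_\varphi(v)-\langle f,\varphi\rangle\big)\le\Psi(\varphi)\int_s^te .\tag{2.7}$$
Equivalently, $Z=-\partial_tv-\operatorname{div}(v\otimes v)-f$ satisfies (C1), in distributions in time, with $\tau=e-\frac12\|v\|^2$.

Relaxed flows are preserved by convex combinations, by mollification in time, and by increasing $e$.

Given $t_*<\infty$, put $I=(t_*,\infty)$. A *margin* is a continuous nondecreasing function $g:[t_*,\infty)\to[0,1]$ with $g(t_*)=0$ and $g>0$ on $I$. Every positive nondecreasing function $G$ on $I$ dominates a margin, for instance $\int_{t_*}^t\exp(t_*-s)\min(G(s),1)\,ds$.

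## 3. A relaxed flow with spare energy

**Proposition 1.** *There are $t_*\in[0,\infty]$ and a relaxed flow $(\bar v,\bar f,\bar e)$ on $[0,\infty)$, with $\bar v\in\mathcal X$ and $\bar v(0)=v_0$, such that:*

*(i) On $[0,t_*)$, the field $\bar v$ is a weak solution, $\bar f=A\bar v$, and $\mathcal E_{\bar v}=E_0$.*

*(ii) If $t_*<\infty$, there is a margin $\bar g$ such that, for all $t>t_*$ and $y\in L^p(0,t;V)$,*
$$\bar e(t)+\int_0^t\langle\bar f,\bar v\rangle-\frac1\theta\int_0^t\langle\bar f-Ay,\bar v-y\rangle\le E_0-\bar g(t).\tag{3.1}$$

**Proof.** *Step 1: a Galerkin limit.* Let $v_n(t)\in V_n$ solve
$$(\partial_tv_n,\varphi)=\int v_n\otimes v_n:D\varphi-\langle Av_n,\varphi\rangle\quad(\varphi\in V_n),\qquad v_n(0)=P_nv_0 .$$
Peano's theorem and the identity $\mathcal E_{v_n}=\frac12\|P_nv_0\|^2$ give a global solution. By (2.2), the sequence is bounded in $L^p_{loc}([0,\infty);V)$. For each $j$, the functions $(v_n,\varphi_j)$ are locally equicontinuous.

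By the Arzelà–Ascoli and Helly theorems, along a subsequence,

- $v_n(t)\rightharpoonup v^0(t)$ and $\mathcal D_{v_n}(t)\to\mathcal D^0(t)$ for every $t$, with $v^0\in\mathcal X$;
- $v_n\rightharpoonup v^0$ in $L^p_{loc}(V)$, and $Av_n\rightharpoonup f^0$ in $L^{p'}_{loc}(V^*)$, where $f^0$ is a viscous force.

Put $e^0=\lim\frac12\|v_n\|^2=E_0-\mathcal D^0$. By lower semicontinuity and Fatou's lemma, $(v^0,f^0,e^0)$ is a relaxed flow. Define two nonnegative defects:
$$h(t)=e^0(t)-\tfrac12\|v^0(t)\|^2,$$
$$\mu(t)=\mathcal D^0(t)-\int_0^t\langle f^0,v^0\rangle=\tfrac12\lim_n\lim_m\mathcal D(v_n,v_m;t).$$
Let $t_*=\inf\{t:h(t)+\mu(t)>0\}$, with $\inf\emptyset=\infty$.

For $t<t_*$ we have $v_n(t)\to v^0(t)$ strongly. By (M1), $f^0=Av^0$ on $(0,t_*)$. So $(v^0,f^0,e^0)$ satisfies (i). If $t_*=\infty$, we are done.

*Step 2: restarting and averaging.* Choose $t_k\ge t_*$, $k\ge1$, not necessarily distinct, with $t_k\to t_*$ and $h(t_k)+\mu(t_k)>0$. Let $v_n^k=v_n$ on $[0,t_k]$. For $t>t_k$, let $v^k_n$ be a Galerkin solution started at time $t_k$ from $P_nv^0(t_k)$.

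Step 1 and a diagonal argument give limits $v^k,f^k,e^k,\mathcal D^k$. The field $v^k$ is weakly continuous also at $t_k$. Thus $(v^k,f^k,e^k)$ is a relaxed flow on $[0,\infty)$, and
$$e^k(t)+\mathcal D^k(t)=E_0-h(t_k)\mathbf 1_{t>t_k}.$$
All bounds are uniform in $k$, so we may define
$$(\bar v,\bar f,\bar e,\bar{\mathcal D})=\sum_{k\ge1}2^{-k}(v^k,f^k,e^k,\mathcal D^k).$$
The relaxed flow $(\bar v,\bar f,\bar e)$ agrees with $(v^0,f^0,e^0)$ on $[0,t_*]$, so it satisfies (i).

*Step 3: proof of (3.1).* The functions
$$\mu_{kl}(t)=\tfrac12\lim_n\lim_m\mathcal D(v^k_n,v^l_m;t)=\tfrac12\Big(\mathcal D^k(t)+\mathcal D^l(t)-\int_0^t\big(\langle f^k,v^l\rangle+\langle f^l,v^k\rangle\big)\Big)$$
are nonnegative and nondecreasing, and $\mu_{kk}(t_k)=\mu(t_k)$. Hence
$$\bar\mu(t):=\bar{\mathcal D}(t)-\int_0^t\langle\bar f,\bar v\rangle=\sum_{k,l}2^{-k-l}\mu_{kl}(t)\ge\sum_{k:\,t_k<t}4^{-k}\mu(t_k).$$

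Fix $t$ and $y$. Put $J=\int_0^t\langle\bar f-Ay,\bar v-y\rangle$ and
$$L_k=\lim_n\mathcal D(v_n^k,y;t)=\mathcal D^k(t)-\int_0^t\big(\langle f^k,y\rangle+\langle Ay,v^k-y\rangle\big).$$
Then $\sum2^{-k}L_k=\bar\mu(t)+J$. By (2.1), $2\mu_{kl}(t)\le K(L_k+L_l)$. Summing with weights $2^{-k-l}$ gives $\bar\mu(t)\le K(\bar\mu(t)+J)$, that is,
$$-\frac J\theta\le\frac{2K-2}{2K-1}\,\bar\mu(t).$$
The left side of (3.1) equals $\bar e+\bar{\mathcal D}-\bar\mu-J/\theta$. It is therefore at most
$$E_0-\sum_{k:\,t_k<t}\Big(2^{-k}h(t_k)+\frac{4^{-k}\mu(t_k)}{2K-1}\Big).$$
The sum is nondecreasing in $t$ and positive for $t>t_*$, so it dominates a margin. ∎

If $t_*=\infty$, part (a) of the Theorem is proved. **In Sections 4–6 we assume $t_*<\infty$.** By weak continuity, $\bar v$ satisfies (1.2) on $[0,t_*]$, and $\mathcal E_{\bar v}(t_*)\le E_0$.

## 4. A Bingham problem restores the viscous law

After time $t_*$, the force $\bar f$ need not equal $A\bar v$. We mix $\bar v$ with a second flow $u$, chosen so that the mixture $\beta\bar v+\theta u$ obeys the viscous law exactly. This requires the force on $u$ to be
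$$B(t)u=\theta^{-1}\big(A(\beta\bar v(t)+\theta u)-\beta\bar f(t)\big).$$

**Proposition 2.** *Let $\tau$ be a margin and $u_*\in H$. There is $u\in C_w([t_*,\infty);H)\cap L^p_{loc}([t_*,\infty);V)$ with $u(t_*)=u_*$ such that $(u,Bu,\frac12\|u\|^2+\tau)$ is a relaxed flow and*
$$\tfrac12\|u(t)\|^2+\int_{t_*}^t\langle Bu,u\rangle\le\tfrac12\|u_*\|^2\qquad(t\ge t_*).\tag{4.1}$$

**Proof.** *Step 1: the two constraints.* Mollify $\Psi|_{V_n}$ on the finite-dimensional space $V_n$ to get a smooth convex function $\Psi_n$ with $|\Psi_n-\Psi|\le1/n$. By subadditivity, $\Psi_n(x+\varphi)-\Psi_n(x)\le\Psi(\varphi)$. Convexity then gives
$$\Psi_n'(x)\varphi\le\Psi(\varphi),\qquad\Psi_n'(x)x\ge\Psi(x)-2/n\qquad(x,\varphi\in V_n).\tag{4.2}$$
These are (C1) and (C2) for the force $\tau\Psi_n'$, up to the error $2/n$.

By Carathéodory's theorem, solve
$$(\partial_tu_n,\varphi)=\int u_n\otimes u_n:D\varphi-\langle Bu_n,\varphi\rangle-\tau\Psi_n'(u_n)\varphi\quad(\varphi\in V_n),\qquad u_n(t_*)=P_nu_* .$$
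The second constraint gives
$$\tfrac12\|u_n(t)\|^2+\int_{t_*}^t\big(\langle Bu_n,u_n\rangle+\tau\Psi(u_n)\big)\le\tfrac12\|u_*\|^2+\frac{2t}n.\tag{4.3}$$
By (2.4), the solutions are global. On bounded intervals they are bounded in $L^\infty(H)\cap L^p(V)$, and $\tau\Psi(u_n)$ is bounded in $L^1$.

*Step 2: compactness.* By the first constraint, the functions $(u_n,\varphi_j)$ are locally equicontinuous for each $j$. Along a subsequence, $u_n(t)\rightharpoonup u(t)$ for every $t$, with $u$ weakly continuous. Also $u_n\rightharpoonup u$ in $L^p_{loc}(V)$, and $Bu_n\rightharpoonup f$ for a viscous force $f$.

Let $t_*<s<T$. Since $\tau\ge\tau(s)>0$ on $[s,T]$, inequality (2.5) bounds $u_n$ in $L^1(s,T;W)$. Moreover, $\|1-P_N\|_{W\to H}\to0$ as $N\to\infty$, and $P_Nu_n\to P_Nu$ pointwise and boundedly for fixed $N$. Hence $u_n\to u$ in $L^1(s,T;H)$. By boundedness, $u_n\to u$ in $L^2(t_*,T;H)$.

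The first constraint therefore passes to the limit. For $t_*\le s<t$ and $\varphi\in Y$,
$$(u(s)-u(t),\varphi)\le\int_s^t\Big(\tau\Psi(\varphi)+\langle f,\varphi\rangle-\int_\Omega u\otimes u:D\varphi\Big).\tag{4.4}$$
By Fatou's lemma, $\int_{t_*}^t\tau\Psi(u)\le\liminf\int_{t_*}^t\tau\Psi(u_n)$. In particular, $u(t)\in Y$ for almost every $t\in I$, and $\|Du\|_{L^\infty}\in L^1_{loc}(I)$.

*Step 3: testing (4.4) with $u$.* Apply (4.4) on $(r,r+\varepsilon)$ with $\varphi=\frac12(u(r)+u(r+\varepsilon))$, which is allowed for almost every $r$. The left side is $\frac12\|u(r)\|^2-\frac12\|u(r+\varepsilon)\|^2$. Use the convexity of $\Psi$, divide by $\varepsilon$, integrate over $r\in(s,t)$ with $s>t_*$, and let $\varepsilon\to0$.

The forward and backward time averages of $u\otimes u$ are bounded in $L^1(\Omega)$, and converge to $u\otimes u$ in $L^1(\Omega)$ at almost every time. Since $\|Du\|_{L^\infty}$ is locally integrable, the convective term tends to $\int_s^t\int u\otimes u:Du=0$ by dominated convergence. The other terms converge by continuity of translations. So, for almost all $s<t$ in $I$,
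$$\tfrac12\|u(s)\|^2\le\tfrac12\|u(t)\|^2+\int_s^t\big(\langle f,u\rangle+\tau\Psi(u)\big).$$
Let $s\downarrow t_*$. By weak lower semicontinuity, the inequality holds with $s=t_*$ for almost every $t$.

*Step 4: identification.* Comparison with (4.3) gives, for almost every $t$,
$$\limsup_n\int_{t_*}^t\langle Bu_n,u_n\rangle\le\int_{t_*}^t\langle f,u\rangle .$$
By (M1), $f=Bu$. So (4.4) is the required inequality (2.7).

Finally, monotonicity gives $\liminf\int_{t_*}^t\langle Bu_n,u_n\rangle\ge\int_{t_*}^t\langle Bu,u\rangle$ for every $t$. Thus (4.3) implies (4.1). ∎

**Definition.** A field $v\in\mathcal X$ is a *subsolution with margin $g$* if $v=\bar v$ on $[0,t_*]$ and $(v,Av,E_0-g-\mathcal D_v)$ is a relaxed flow on $I$. It is *regular* if $v\in C(I;H)$ and
$$Z_v:=-\partial_tv-\operatorname{div}(v\otimes v)-Av\in C(I;X).$$

For regular $v$, the relaxed-flow condition says that at every $t\in I$,
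$$\mathcal E_v\le E_0-g,\qquad\langle Z_v,\varphi\rangle\le(E_0-g-\mathcal E_v)\Psi(\varphi)\quad(\varphi\in Y).\tag{4.5}$$

**Proposition 3.** *There is a subsolution with margin $\beta\bar g/2$.*

**Proof.** Apply Proposition 2 with $u_*=\bar v(t_*)$ and $\tau=\beta\bar g/2$. Extend $u$ by $\bar v$ on $[0,t_*]$, where then $Bu=A\bar v$. By (4.1),
$$\tfrac12\|u(t)\|^2+\int_0^t\langle Bu,u\rangle\le E_0 .$$
Put $v=\beta\bar v+\theta u$ and $e=\beta\bar e+\theta(\frac12\|u\|^2+\tau)$. Since $\beta\bar f+\theta Bu=Av$, the triple $(v,Av,e)$ is a relaxed flow on $I$.

We have $\bar v-v=\theta(\bar v-u)$ and $\bar f-Av=\theta(\bar f-Bu)$. Therefore
$$\langle Av,v\rangle=\beta\langle\bar f,\bar v\rangle+\theta\langle Bu,u\rangle-\frac\beta\theta\langle\bar f-Av,\bar v-v\rangle .$$
Using (3.1) with $y=v$, we get
$$e+\mathcal D_v\le\beta(E_0-\bar g)+\theta(E_0+\tau)\le E_0-\beta\bar g/2 .$$
Increasing $e$ to $E_0-\beta\bar g/2-\mathcal D_v$ finishes the proof. ∎

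## 5. Regularisation in time

The next lemma restores the viscous law after a perturbation. In case (E), its hypothesis (5.1) is omitted and $z=0$. Let $J_j=[t_*+2^j,t_*+2^{j+1}]$ for $j\in\mathbb Z$.

**Lemma 4.** *Let $v$ be a subsolution and $\eta$ a margin. There are numbers $\varepsilon_j>0$ with the following property. Suppose $\tilde v\in L^\infty(I;H)\cap L^p_{loc}(I;V)$ and $\tilde f=-\operatorname{div}\tilde\Sigma$ satisfy*
$$\|D(\tilde v-v)\|_{L^p(J_j\times\Omega)}+\|\tilde\Sigma-S(Dv)\|_{L^{p'}(J_j\times\Omega)}\le\varepsilon_j\qquad(j\in\mathbb Z).\tag{5.1}$$
*Then there is $z\in C([t_*,\infty);H)$ such that the field $v'$, equal to $v$ on $[0,t_*]$ and to $\tilde v+z$ on $I$, lies in $L^p_{loc}([0,\infty);V)$ and satisfies on $I$*
$$\partial_tz+Av'=\tilde f,\qquad\|z(t)\|+\mathcal D(v',v;t)+|\mathcal D_{v'}(t)-\mathcal D_v(t)|\le\eta(t).\tag{5.2}$$

**Proof.** Put $\alpha_1=[\tilde v-v]$, $\alpha_2=\|\tilde\Sigma-S(Dv)\|_{L^{p'}(\Omega)}$, $M=1+[v]$, and
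$$\Theta(t)=\int_{t_*}^t\big(M^{p-1}\alpha_1+\alpha_1^p+M\alpha_2+\alpha_2^{p'}\big).$$
Given $\kappa>0$, use Hölder's inequality to choose $\varepsilon_j$ so that the integral over $J_j$ is at most $\kappa2^{-|j|}\eta(\min J_j)^2$. Since $\eta$ is nondecreasing, $\Theta\le3\kappa\eta^2$.

In particular, $\tilde v$ and $\tilde\Sigma$ have the integrability up to $t_*$ required in (M2). We obtain $z$ with $z(t_*)=0$ and $\partial_tz+A(\tilde v+z)=\tilde f$.

Put $r=\langle Av'-Av,v'-v\rangle$. The energy identity for $z$ reads
$$\tfrac12\|z(t)\|^2+\int_{t_*}^tr=\int_{t_*}^t\big(\langle Av'-Av,\tilde v-v\rangle+\langle\tilde f-Av,z\rangle\big).$$
By (2.2), $[v'-v]\le C(r^{1/p}+M)$. So the integrand on the right is at most
$$C[v'-v]^{p-1}\alpha_1+\alpha_2\big([v'-v]+\alpha_1\big)\le\tfrac12r+C\Theta' .$$
Hence $\|z(t)\|^2+\mathcal D(v',v;t)\le C\kappa\eta(t)^2$. By (2.3) and $\mathcal D_v\le E_0$,
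$$|\mathcal D_{v'}(t)-\mathcal D_v(t)|\le C\mathcal D(v',v;t)+C\mathcal D(v',v;t)^{1/2}.$$
A small $\kappa$ gives (5.2). ∎

**Lemma 5.** *If there is a subsolution $v$ with margin $g$, then there is a regular subsolution with margin $g/2$.*

**Proof.** Let $e=E_0-g-\mathcal D_v$, a continuous function. Let $\eta=\kappa g$, with $\kappa>0$ a small constant.

Testing (2.7) with $\pm\varphi\in Y_0$ shows that $v(t)-v(t_*)\perp Y_0$. By (2.6), this difference is continuous in time with values in $X$.

Take a locally finite partition of unity $\chi_i\in C_c^\infty(I)$, $\chi_i\ge0$, and nonnegative time mollifiers $\rho_i$ of small support. Define
$$(\tilde v,\tilde\Sigma,\tilde e)=\sum_i\chi_i\,\rho_i*(v,S(Dv),e),\qquad F=\sum_i\chi_i'\,(\rho_i*v-v).$$
By local finiteness, we can choose the $\rho_i$ so that (5.1) holds and
$$|\tilde e-e|+\|\tilde v-v\|_*+\|F\|_*\le\eta\quad\text{on }I.$$

Each mollified triple is a relaxed flow near $\operatorname{supp}\chi_i$, and $\sum\chi_i'=0$. By convexity, $\tilde e\ge\frac12\|\tilde v\|^2$ and
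$$-(\partial_t\tilde v,\varphi)+(F,\varphi)+\mathcal Q_\varphi(\tilde v)-\langle\tilde f,\varphi\rangle\le\tilde e\,\Psi(\varphi),\tag{5.3}$$
where $\tilde f=-\operatorname{div}\tilde\Sigma$.

Let $v'$ be given by Lemma 4. It is bounded in $H$ and strongly continuous on $I$. It is weakly continuous at $t_*$, because $\eta(t_*)=0$. Moreover,
$$Z_{v'}=-\partial_t\tilde v-\tilde f-\operatorname{div}(v'\otimes v').$$
This lies in $C(I;X)$, since $\tilde v$ and $\tilde\Sigma$ are smooth in time and $\partial_t\tilde v\perp Y_0$. By (5.2) and (5.3),
$$\langle Z_{v'},\varphi\rangle\le\big(\tilde e-\tfrac12\|\tilde v\|^2+C\eta\big)\Psi(\varphi),$$
$$0\le\tilde e-\tfrac12\|\tilde v\|^2\le E_0-g-\mathcal E_{v'}+C\eta .$$
For small $\kappa$, this is (4.5) with margin $g/2$. ∎

## 6. Convex integration

Call $a\in C_c^\infty(\Omega)$ an *amplitude* if it is supported in an open ball of radius less than $1/4$ contained in $\Omega$.

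The next lemma turns (C1) into a positive Reynolds stress supported away from the boundary, with exactly the prescribed energy.

**Lemma 6.** *Let $Z\in X$ and $\tau>0$ satisfy $\langle Z,\varphi\rangle\le\tau\Psi(\varphi)$ for all $\varphi\in Y$. For every $\varepsilon>0$ there is a finite sum $R=\sum a_i^2\,\xi_i\otimes\xi_i$, with amplitudes $a_i$ and constant unit vectors $\xi_i$, such that*
$$\tfrac12\sum\|a_i\|^2=\tau,\qquad\|Z-\operatorname{div}R\|_*\le\varepsilon .$$

**Proof.** The sums with $\frac12\sum\|a_i\|^2=\tau$ form a convex set $\mathcal C\subset L^1(\Omega;\mathbb S)$. Write $Z=\operatorname{div}E$, and let
$$\mathcal N=\{N\in L^1(\Omega;\mathbb S):\operatorname{div}N=0\text{ on }Y\}.$$
It suffices to show that $E$ lies in the $L^1$-closure of $\mathcal C+\mathcal N$.

Otherwise, the Hahn–Banach theorem gives $G\in L^\infty(\Omega;\mathbb S)$ with
$$-\int E:G>\sup_{R\in\mathcal C,\,N\in\mathcal N}\Big(-\int(R+N):G\Big).$$
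Then $G$ annihilates $\mathcal N$, which contains the $L^2$-orthogonal complement of the closed space $D(W)$. So $G=D\varphi$ for some $\varphi\in Y$.

Concentrating a single amplitude at Lebesgue points of $G$ shows that the supremum equals $\tau\Psi(\varphi)$. Thus $\langle Z,\varphi\rangle>\tau\Psi(\varphi)$, a contradiction. ∎

The restriction $p<2d/(d+2)$, rather than just $p<2$, is needed only in the next lemma.

**Lemma 7.** *Let $\mathcal B\subset\Omega$ be an open ball of radius less than $1/4$. Let $a\in C_c^\infty(I\times\mathcal B)$, $|\xi|=1$ and $\varepsilon>0$. There is a smooth divergence-free field $w$, supported in $\operatorname{supp}a$, such that at every time $w\perp Y_0$ and*
$$\|w\|_{L^1}+[w]+\big|\|w\|^2-\|a\|^2\big|+\big\|\partial_tw+\operatorname{div}(w\otimes w-a^2\xi\otimes\xi)\big\|_*\le\varepsilon.\tag{6.1}$$

**Proof.** Choose orthonormal coordinates on $\mathcal B$ with $\xi=e_1$. Fix $\sigma\in(0,\frac12)$. In case (P) we have $d(\frac1p-\frac12)>1$, so we may also require
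$$(d-2\sigma)\Big(\frac1p-\frac12\Big)>1+\sigma.\tag{6.2}$$
For small $r>0$ set
$$\ell=r^{1-2\sigma},\quad m=\ell r^{d-1}=r^{d-2\sigma},\quad\lambda=r^{-\sigma},\quad\omega=r^{-\sigma}m^{-1/2},\quad q=2d/\sigma .$$
Then $r^\sigma m^{-1/q}\le r^{\sigma/2}$. The implicit constants below may depend on $a$ and $\sigma$, but not on $r$ or $t$.

*Profiles.* Fix $\Gamma\in C_c^\infty((0,1)^d)$ with $\|\partial_2^2\Gamma\|_{L^2}=1$. Let $G$ be the $\mathbb Z^d$-periodic extension of
$$r^2m^{-1/2}\,\Gamma(y_1/\ell,\ y_2/r,\dots,y_d/r).$$
Put $U=\partial_2^2G$, so that $\int_{\mathbb T^d}U^2=1$. Let $N$ be the mean-zero periodic solution of $\Delta N=U^2-1$. Scaling and the Calderón–Zygmund estimate give, on $\mathbb T^d$,
$$
\begin{aligned}
\|\partial^\alpha G\|_{L^s}&\lesssim r^{2-|\alpha|+2\sigma\alpha_1}m^{1/s-1/2}&&(1\le s<\infty),\\
\|N\|_{W^{2+j,s}}&\lesssim r^{-j}m^{1/s-1}&&(1<s<\infty,\ j=0,1).
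\end{aligned}\tag{6.3}
$$
We evaluate periodic functions at $y=\lambda(x-\omega te_1)$. Their $L^s(\mathcal B)$ norms are then bounded by a constant times their $L^s(\mathbb T^d)$ norms.

*Definition of $w$.* Put $\phi=\lambda^{-2}aG(y)$ and $\zeta=\omega^{-1}\lambda^{-2}a^2N(y)$. Define
$$w_1=\partial_2^2\phi\,e_1-\partial_1\partial_2\phi\,e_2,\qquad w_2=\Delta\zeta\,e_1-\nabla\partial_1\zeta,\qquad w=w_1+w_2 .$$
Both parts are divergence free. They consist of second derivatives of compactly supported functions, so they are orthogonal to affine fields, and hence to $Y_0$.

*Size.* By (6.3),
$$\|w_1-aU(y)e_1\|\lesssim r^{2\sigma},\qquad\|w_2\|\lesssim\omega^{-1}m^{-1/2}=r^\sigma .$$
Consequently,
$$\|w\|_{L^1}\lesssim m^{1/2}+r^\sigma,\qquad\|w\otimes w-a^2U(y)^2e_1\otimes e_1\|_{L^1}\lesssim r^\sigma.\tag{6.4}$$
In case (P), (6.3) also gives $\|\nabla w\|_{L^p}\lesssim\lambda r^{-1}m^{1/p-1/2}$, which tends to zero by (6.2).

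One integration by parts gives
$$\Big|\int a^2(U(y)^2-1)\Big|\lesssim\lambda^{-1}\|\nabla N\|_{L^{q'}}\lesssim r^{\sigma/2}.$$
So the first three terms of (6.1) tend to zero with $r$.

*The equation.* Let $\varphi\in Y$ with $\|D\varphi\|_{L^\infty}\le1$. The functional in (6.1) vanishes on $Y_0$, so we may assume $\varphi\perp Y_0$. Then $\|\varphi\|_{W^{1,q}}\lesssim1$ by (2.5). First,
$$|(\partial_tw_1,\varphi)|\lesssim\|\partial_t\partial_2\phi\|_{L^{q'}}\lesssim\omega r^{2\sigma}m^{1/2-1/q}\le r^{\sigma/2}.$$
Next, since $\varphi$ is divergence free,
$$\big\langle\partial_tw_2+\operatorname{div}\big(a^2(U(y)^2-1)e_1\otimes e_1\big),\varphi\big\rangle=\int F\,\varphi\cdot e_1,$$
where $F=\partial_t\Delta\zeta+\partial_1\big(a^2(\Delta N)(y)\big)$.

When $F$ is expanded, the two terms $\mp\lambda a^2(\partial_1\Delta N)(y)$ cancel. Every remaining term has the form $b\,\lambda^{|\alpha|-2}(\partial^\alpha N)(y)$ with $|\alpha|\le2$, where $b$ is a derivative of $a^2$ times a bounded constant. Integrating by parts once in the terms with $|\alpha|=2$ gives
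$$\Big|\int F\,\varphi\cdot e_1\Big|\lesssim\lambda^{-1}\|N\|_{W^{1,q'}}\|\varphi\|_{W^{1,q}}\lesssim r^{\sigma/2}.$$
Together with (6.4), this proves (6.1) for small $r$. ∎

**Proposition 8.** *Let $v$ be a regular subsolution with margin $g$. There is a regular subsolution $v'$ with margin $g/4$ such that, on $I$,*
$$E_0-\mathcal E_{v'}\le g,\qquad\|Z_{v'}\|_*\le g,\qquad\mathcal D(v',v;\cdot)\le g,\qquad\|v'-v\|^2\le C(E_0-\mathcal E_v).$$

**Proof.** Let $\eta=\kappa g$, with $\kappa>0$ a small constant, and let $\tau=E_0-\mathcal E_v-g/2$. By (4.5), $\tau$ is continuous on $I$, $g/2\le\tau\le E_0$, and $\langle Z_v,\varphi\rangle\le\tau\Psi(\varphi)$.

*The stress.* Choose a locally finite family $\chi_j\in C_c^\infty(I)$ with $\sum\chi_j^2=1$, such that $Z_v$ and $\tau$ oscillate by at most $\min_{\operatorname{supp}\chi_j}\eta$ on $\operatorname{supp}\chi_j$. Apply Lemma 6 at one time in each support, and multiply the resulting amplitudes by $\chi_j$.

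After relabelling, we obtain $R=\sum_{i\ge1}a_i^2\xi_i\otimes\xi_i$, with $a_i(t,x)$ as in Lemma 7, such that
$$\|Z_v-\operatorname{div}R\|_*\le2\eta,\qquad\Big|\tfrac12\sum\|a_i\|^2-\tau\Big|\le\eta.\tag{6.5}$$
The time supports $T_i$ of the $a_i$ are compact and locally finite in $I$.

*The perturbation.* Choose $w_1,w_2,\dots$ successively, applying Lemma 7 to $(a_i,\xi_i)$. We require that both the left side of (6.1) and the integral
$$\int_\Omega|w_i|\Big(|v|+\sum_{l<i}|w_l|\Big)$$
be at most $2^{-i}\min_{T_i}\eta$ at every time.

This is possible for the following reason. On $T_i$, the bracket ranges over a compact subset of $L^2$. As the tolerance in Lemma 7 tends to zero, $w_i$ stays bounded in $L^2$ and tends to zero in $L^1$, uniformly in time.

In case (P) we also require $\|Dw_i\|_{L^p(J_j\times\Omega)}\le2^{-i}\varepsilon_j$ for the finitely many $J_j$ that meet $T_i$, with $\varepsilon_j$ from Lemma 4.

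Let $w=\sum w_i$. It is smooth on $I\times\Omega$, with $\|w\|_{L^1}\le\eta$ and $\|w\|^2\le2\tau+5\eta$. Apply Lemma 4 with $\tilde v=v+w$ and $\tilde\Sigma=S(Dv)$, obtaining $v'=v+w+z$.

The field $v'$ is bounded in $H$ and strongly continuous on $I$. It is weakly continuous at $t_*$, since $\eta(t_*)=0$. The asserted bounds on $\|v'-v\|$ and $\mathcal D(v',v;\cdot)$ follow from (5.2) and the bound on $\|w\|$.

*Energy and residual.* The bounds on the cross terms and on $z$ give
$$\Big\|v'\otimes v'-v\otimes v-\sum w_i\otimes w_i\Big\|_{L^1}\le C\eta.\tag{6.6}$$
Taking traces and using (6.1), (6.5) and (5.2), we get $|\mathcal E_{v'}-\mathcal E_v-\tau|\le C\eta$. That is,
$$|E_0-\mathcal E_{v'}-g/2|\le C\eta .$$
Since $\partial_tz+Av'=Av$,
$$Z_{v'}=Z_v-\partial_tw-\operatorname{div}(v'\otimes v'-v\otimes v)\in C(I;X).$$
By (6.1), (6.5) and (6.6), $\|Z_{v'}\|_*\le C\eta$.

For small $\kappa$ we therefore have
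$$\tfrac38g\le E_0-\mathcal E_{v'}\le g,\qquad\|Z_{v'}\|_*\le g,\qquad\langle Z_{v'},\varphi\rangle\le\tfrac18g\,\Psi(\varphi).$$
This gives (4.5) with margin $g/4$, and the remaining assertions. ∎

## 7. Proof of the Theorem

**Part (a).** We may assume $t_*<\infty$. Proposition 3 and Lemma 5 give a regular subsolution $v^{(0)}$ with some margin $g\le1$. Iterating Proposition 8 gives regular subsolutions $v^{(k)}$ with margins $4^{-k}g$. For $k\ge1$ they satisfy, on $I$,
$$0\le E_0-\mathcal E_{v^{(k)}}\le4^{1-k},\qquad\|Z_{v^{(k)}}\|_*\le4^{1-k},$$
$$\|v^{(k+1)}-v^{(k)}\|^2+\mathcal D(v^{(k+1)},v^{(k)};\cdot)\le C4^{-k}.$$
All of them equal $\bar v$ on $[0,t_*]$. Hence $v^{(k)}$ converges in $H$, uniformly on $[0,\infty)$, to a weakly continuous field $v$.

In case (P), (1.1) and Hölder's inequality give, with norms taken on $(0,T)\times\Omega$,
$$\|Du-Du'\|_{L^p}^2\le C\,\mathcal D(u,u';T)\,\big\|\delta+|Du|+|Du'|\big\|_{L^p}^{2-p}.$$
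The last factor is bounded along our sequence, by (2.2) and $\mathcal D_{v^{(k)}}\le E_0$. So $v^{(k)}\to v$ in $L^p(0,T;V)$. By (2.2), $S(Dv^{(k)})\to S(Dv)$ in $L^{p'}$.

Thus, in both cases, $v\in\mathcal X$ and $\mathcal E_v=E_0$ on $I$. For $t_*<s<t$ and $\varphi\in Y$,
$$(v(t)-v(s),\varphi)=\int_s^t\!\!\int_\Omega\big(v\otimes v-S(Dv)\big):D\varphi .$$
Let $s\downarrow t_*$, and use Proposition 1(i) on $[0,t_*]$. This gives (1.2) for all $t$, and $\mathcal E_v(t)=E_0$ for all $t\ne t_*$. Finally, $\mathcal E_v(t_*)=\mathcal E_{\bar v}(t_*)\le E_0$.

**Part (b).** By (a), every datum has a weak solution with constant total energy on some interval $[0,T)$ with $T>0$. Indeed, take $T=t_*$ if $t_*>0$, and $T=\infty$ if $t_*=0$.

Consider all pairs $(T,v)$, $0<T\le\infty$, where $v$ is a weak solution on $[0,T)$ with datum $v_0$, and $\mathcal E_v$ is non-increasing and right-continuous. Order these pairs by extension. The union of a chain is an upper bound, so Zorn's lemma gives a maximal pair $(T,v)$.

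Suppose $T<\infty$. The energy bound gives $v\in L^\infty(0,T;H)\cap L^p(0,T;V)$. By (1.2), $v(t)$ has a weak limit $v_T$ as $t\uparrow T$, and
$$\tfrac12\|v_T\|^2+\mathcal D_v(T)\le\inf_{t<T}\mathcal E_v(t).$$
Continue $v$ from $v_T$ with constant total energy for a positive time. This contradicts maximality, so $T=\infty$. ∎
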